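\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Cuspidal cubic forms at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

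\begin{abstract}
Hooley, Heath-Brown and Wang have determined, under hypotheses on Hasse--Weil $L$-functions, roughly how many integers are sums of three cubes. We prove an unconditional counterpart for the cuspidal form $x^3+y^2z$. Almost every positive integer $n$, and almost every prime, is a value of this form with all three variables at most $n^{1/3}(\log n)^{O(1)}$. The exponent $1/3$ is optimal, and the logarithmic factor cannot be replaced by a constant. Consequently, every cuspidal ternary cubic form takes $\gg N/(\log N)^{O(1)}$ values in $[-N,N]$ on the box $[-N^{1/3},N^{1/3}]^3$. This comes within a power of $\log N$ of answering a question of Wang. The main ingredient is a bound for clusters of Farey fractions with square denominators, weighted by a cubic Weyl sum, in the critical range of the large sieve.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

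\section{Introduction}

Let $F\in\ZZ[x,y,z]$ be a cubic form. A box of side $X$ contains about $X^3$ integer points, and $F$ maps them into an interval of length $O(X^3)$. So there are only just enough points for $F$ to represent a typical integer $n$ using variables of size about $|n|^{1/3}$. To show that it does so, one has to control the solutions of $F(\mathbf{x})=F(\mathbf{x}')$. This equation sits at the square-root barrier of the circle method: even with square-root cancellation, the minor arcs contribute $X^3$, the order of the main term.

The best studied case is $F=x^3+y^3+z^3$. Unconditionally, $\gg N^{0.91709477}$ integers up to $N$ are sums of three nonnegative cubes \cite{Woo15}. The following results go much further, but are conditional.

\begin{theorem*}[Hooley \cite{Hoo86,Hoo97}; Heath-Brown \cite{HB98}; Wang \cite{Wan21}]
If certain Hasse--Weil $L$-functions are automorphic and satisfy GRH, then $\gg_\epsilon N^{1-\epsilon}$ integers up to $N$ are sums of three nonnegative cubes. If suitable cases of the Ratios and Square-free Sieve Conjectures also hold, then the count is $\gg N$, and almost all $n\not\equiv\pm4\bmod 9$ are sums of three integer cubes.
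\end{theorem*}

Over $\mathbb{F}_q[t]$, Browning, Glas and Wang \cite{BGW24} obtain a density-one theorem with variables of essentially minimal size, again under the Ratios Conjecture. For the Markoff polynomial, Ghosh and Sarnak \cite{GS22} have an unconditional density-one theorem, with variables as large as $|n|^{1/2}$. Wang \cite{Wan25} has asked whether \emph{any} ternary cubic polynomial, homogeneous or non-cylindrical, takes $\gg N$ values in $[-N,N]$ on $[-N^{1/3},N^{1/3}]^3$.

We treat the geometrically irreducible form
\[
P(x,y,z):=x^3+y^2z,
\]
which defines a plane cubic with a cusp. Since $P(0,1,n)=n$, the whole problem here lies in the size of the variables. We reach the optimal size up to logarithms, with no unproved hypothesis.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $N\ge3$ and $1\le T\le N^{1/4}$. Then all but $O(N(\log N)^{C_0}T^{-1/9})$ integers $n\in[1,N]$ can be written as
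\[
n=x^3+y^2z,\qquad 1\le x,y\le n^{1/3},\qquad 1\le z\le Tn^{1/3},
\]
where $x$ is prime and $y,z$ are integers.
\end{theorem}

\begin{corollary}\label{cor:almost-all}
For each $A>0$ there exists $B>0$ such that all but $O_A(N/(\log N)^A)$ integers $n\in[1,N]$ are of the form $P(x,y,z)$ with $1\le x,y,z\le n^{1/3}(\log n)^B$. In particular, for some absolute $B$, this holds for $100\%$ of positive integers and for $100\%$ of primes.
\end{corollary}

Call a ternary cubic form \emph{cuspidal} if it defines a geometrically irreducible plane curve with a cusp.

\begin{corollary}\label{cor:values}
There is an absolute constant $C_1$ such that for every cuspidal $F\in\ZZ[x,y,z]$ and all $N\ge 3$,
\[
\#\bigl([-N,N]\cap F(\ZZ^3\cap[-N^{1/3},N^{1/3}]^3)\bigr)\gg_F N/(\log N)^{C_1}.
\]
\end{corollary}

We know of no earlier unconditional result of the type of Corollary~\ref{cor:almost-all} or~\ref{cor:values} for a geometrically irreducible ternary cubic form, even with $N^\epsilon$ in place of the logarithms. Some growth of $T$ is necessary in Theorem~\ref{thm:main}; compare \cite{BGW24} for sums of three cubes.

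\begin{proposition}\label{prop:necessary}
Fix $T\ge1$. For large $N$, there are $\gg_T N$ integers $n\in[1,N]$ that are not of the form $P(x,y,z)$ with $|x|,|y|,|z|\le TN^{1/3}$.
\end{proposition}

Our results fall short in two ways. They say nothing new about sums of three cubes, and they miss the positive density in Wang's question by a power of $\log N$. Remark~\ref{rmk:limits} explains both limitations.

We now give some context. The standard route to Theorem~\ref{thm:main} is the large sieve for the fractions $a/y^2$ with $y\le Y$, on an interval of length $N$. The bound of Baier and Zhao \cite{BZ08} for the large sieve constant is
\[
\ll_\epsilon (NY)^\epsilon\bigl(Y^3+N+\min(NY^{1/2},N^{1/2}Y^2)\bigr).
\]
Used in the variance argument of \S\ref{sec:endgame}, it allows $Y$ up to about $N^{5/18}$, and so needs $z$ as large as $N^{4/9+\epsilon}$. We require $Y$ near $N^{1/3}$, where the bound exceeds Zhao's conjectured $(NY)^\epsilon(Y^3+N)$ \cite{Zha04} by a factor $Y^{1/2}$. See \cite{BCLZ26} for recent work on that conjecture. We circumvent it by using the arithmetic of the cubes and of the moduli together.

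Browning, Munshi and Wang \cite{BMW26} recently crossed the square-root barrier for the fourfold $x_1y_1^2+x_2y_2^2+x_3y_3^2=0$, by means of unusually strong cancellation in its complete exponential sums. Our fourfold $P(\mathbf{x})=P(\mathbf{x}')$ has a difference of two cubes in place of one of their three terms. Our argument uses neither complete sums nor the delta method.

\subsection{Proof overview}

Let $N=X^3$, and let $Y$ be slightly smaller than $X$. We count pairs $(x,y)$ with $x\le X$, $y\asymp Y$ and $y^2\mid n-x^3$. The variance of this count over $n\asymp N$ is governed by $\int|f|^2w^2$. Here $f$ is a cubic Weyl sum, and $w(\alpha)$ is the number of fractions $a/y^2$ within $1/N$ of $\alpha$. The mean of $w$ is $O(1)$. The danger is that $f$ might be large where $w$ is large.

In \S\ref{sec:moduli} we choose the $y$ to be products of primes from a chain of ranges, so that they form the leaves of a tree. A cluster of fractions picks out a subtree, and its size is determined by the branchings of that subtree. A branching at the node $k$ (the square of a partial product) means that two fractions in the cluster have denominators divisible by $k$. This event has two useful properties. It is rare, by an elementary count of \emph{pairs} of fractions. It is also detected by a function of $k\alpha$, so that $|f|^2$ can be replaced by its average over a fibre of $\alpha\mapsto k\alpha$. That average involves only pairs $x\equiv x'\bmod k$, and a divisor bound (\S\ref{sec:fibres}) shows that it is nearly constant. In \S\ref{sec:clusters} the two savings together pay for Cauchy--Schwarz over the nodes. The proofs are completed in \S\ref{sec:endgame}.

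Forcing a common factor on some variables, so as to put a congruence on the others, is the idea behind Vaughan's iterative method \cite{Vau89}. The averaging over moduli in Lemma~\ref{lem:fibre} is modelled on \cite{Vau86}. The language of fibres, and the use of primes from disjoint ranges that can be removed in varying numbers, come from Chow and Dietmann \cite{CD26}; see also \cite{Dav26}. What we add is the tree decomposition of Farey clusters, through which no information beyond pairs of fractions is needed.

\subsection{Conventions}

Implied constants are absolute unless a subscript says otherwise. We put $\TT:=\RR/\ZZ$ and $e(t):=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\ZZ$. Integrals without limits are over $\TT$. We write $t_+:=\max(t,0)$, and $\tau(n)$ is the number of positive divisors of $n\ne0$.

In \S\S\ref{sec:fibres}--\ref{sec:clusters} and \S\ref{subsec:variance}, we fix reals $X$, $H$ with $H_0\le H\le X^{1/8}$, where $H_0$ is a large absolute constant, and we let
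\[
N:=X^3,\qquad Y:=X/H^4,\qquad \LL:=\log X.
\]
Let $\cX$ be the set of primes $x\le X$ with $x\equiv1\bmod3$, so that $|\cX|\gg X/\LL$, and let
\[
f(\alpha):=\sum_{x\in\cX}e(\alpha x^3).
\]

\section{Background on divisor sums and fibres}\label{sec:fibres}

We first record a divisor estimate of van der Corput type; cf.~\cite{Lan89}.

\begin{lemma}\label{lem:divisor}
If $b\in\ZZ$ and $1\le|b|\le X$, then $\sum_{1\le s\le2X}\tau(3s^2+b^2)^2\ll\tau(b)^7X\LL^{O(1)}$.
\end{lemma}

\begin{proof}
Write an integer $m>1$ as a product of primes $p_1\ge p_2\ge\cdots$. Then $m=p_1d_1d_2$, where $d_1=p_2p_4\cdots$ and $d_2=p_3p_5\cdots$ are both at most $m^{1/2}$. Since $\tau(m)\le2\tau(d_1)\tau(d_2)$, we have
\begin{equation}\label{eq:small-divisor}
\tau(m)^2\le4\sum_{d\mid m:\ d\le m^{1/2}}\tau(d)^4.
\end{equation}

Let $\rho(d)$ be the number of $s\bmod d$ with $d\mid3s^2+b^2$. Consider a prime power $p^l$, and let $p^i=\gcd(p^l,b)$. If $2i\ge l$, the congruence reads $p^l\mid3s^2$, and has at most $3p^i$ solutions. If $2i<l$, it has no solutions when $p=3$. When $2i<l$ and $p\ne3$, it forces $s=p^is'$, where the unit $s'$ has at most four possible values modulo $p^{l-2i}$. So $\rho(p^l)\le4p^i$ in every case, and $\rho(d)\le\tau(d)^2\gcd(d,b)$.

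Since $3s^2+b^2\le16X^2$, it follows from \eqref{eq:small-divisor} that the sum in the lemma is
\[
\ll X\sum_{d\le4X}\frac{\tau(d)^6\gcd(d,b)}{d}
\le X\sum_{c\mid b}\tau(c)^6\sum_{d\le4X}\frac{\tau(d)^6}{d}
\ll\tau(b)^7X\LL^{O(1)}.\qedhere
\]
\end{proof}

Call an integer $k\ge1$ \emph{inert} if all its prime factors are $2\bmod3$; this includes $k=1$. If $k$ is inert, then the elements of $\cX$ are units modulo $k$, and $(\ZZ/k\ZZ)^\times$ has order prime to $3$. Therefore
\begin{equation}\label{eq:injective}
x^3\equiv x'^3\bmod k\iff x\equiv x'\bmod k\qquad(x,x'\in\cX).
\end{equation}

\begin{lemma}\label{lem:fibre}
Let $\cK$ be a finite set of inert integers, and let $g\in L^2(\TT)$ be nonnegative. Then
\[
\sum_{k\in\cK}\int|f(\alpha)|^2g(k\alpha)\,d\alpha
\ll X|\cK|\int g+X\LL^{O(1)}\biggl(\sum_{k\in\cK}\frac{\tau(k)^7}{k}\biggr)^{1/2}\|g\|_2.
\]
\end{lemma}

\begin{proof}
Let $\gamma(n):=\int g(\beta)e(n\beta)\,d\beta$. For $m\in\ZZ$, the integral $\int e(m\alpha)g(k\alpha)\,d\alpha$ equals $\gamma(m/k)$ if $k\mid m$, and vanishes otherwise. So by \eqref{eq:injective}, the left-hand side equals
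\[
|\cX|\,|\cK|\int g+\sum_{n\ne0}R(n)\gamma(n),
\]
where $R(n)$ counts the triples $(k,x,x')\in\cK\times\cX^2$ with $x\equiv x'\bmod k$ and $x^3-x'^3=kn$. By Cauchy--Schwarz and Parseval, it is enough to show that
\begin{equation}\label{eq:energy}
\sum_{n\ne0}R(n)^2\ll X^2\LL^{O(1)}\sum_{k\in\cK}\tau(k)^7/k.
\end{equation}

Given a triple counted by $R(n)$, let $s=x+x'$ and $b=x-x'=kh$. Then
\[
4n=h(3s^2+b^2),
\]
and $(h,s,b)$ determines the triple. An integer $m\ge1$ has at most $6\tau(m)$ representations as $3s^2+b^2$, by factorization in $\QQ(\sqrt{-3})$. Hence $R(n)\ll\tau(4n)^2$. Applying this to one factor of $R(n)^2$ and expanding the other, we get
\[
\sum_{n\ne0}R(n)^2\ll\sum_{k\in\cK}\ \sum_{1\le|h|\le X/k}\tau(h)^2\sum_{1\le s\le2X}\tau(3s^2+k^2h^2)^2.
\]
By Lemma~\ref{lem:divisor}, this is $\ll X\LL^{O(1)}\sum_{k\in\cK}\tau(k)^7\sum_{1\le h\le X/k}\tau(h)^9$, which gives \eqref{eq:energy}.
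\end{proof}

\section{Choosing the moduli}\label{sec:moduli}

We need a set of moduli that has density $\LL^{-O(1)}$, and whose tree does not branch too quickly.

Let $\sigma_l:=\sum_{0\le i<l}(5/4)^i=4((5/4)^l-1)$. Since $Y\ge H$, there is a largest integer $L\ge1$ with $Y^{1/\sigma_L}\ge H$. Let
\[
A_1:=Y^{1/\sigma_L},\qquad A_{j+1}:=A_j^{5/4}\quad(1\le j<L).
\]
Since $\sigma_{L+1}\le\frac94\sigma_L$ and $\sigma_L\le\LL$, we have
\begin{equation}\label{eq:scales}
H\le A_1\le H^{9/4},\qquad L\ll\log\LL,\qquad\prod_{j\le L}A_j=Y,\qquad\prod_{i<j}A_i=(A_j/A_1)^4.
\end{equation}
Let $I_j$ be the set of primes $p\equiv2\bmod3$ with $A_j^{9/10}<p\le A_j^{11/10}$. These sets are disjoint, because $\frac54\cdot\frac9{10}>\frac{11}{10}$. Define
\[
\cY:=\{p_1\cdots p_L:\ p_j\in I_j\text{ for all }j\}\cap(Y/2,Y].
\]

\begin{lemma}\label{lem:moduli}
We have $|\cY|\gg Y\LL^{-O(1)}$. Also, if $1\le j\le L$ and $p_i\in I_i$ for all $i<j$, then
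\begin{equation}\label{eq:branching}
|I_j|\le H^3(p_1\cdots p_{j-1})^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
For each $j<L$, choose $p_j\in I_j\cap(A_j^{0.98},A_j^{1.02}]$. The reciprocals of the available primes sum to at least $1/100$, since $H_0$ is large. Let $m=p_1\cdots p_{L-1}$. By \eqref{eq:scales}, $m=(Y/A_L)^{1+\theta}$ with $|\theta|\le0.02$, and $1\le Y/A_L\le A_L^4$. So $A_L^{0.92}\le Y/m\le A_L^{1.08}$. Hence every prime $p_L\equiv2\bmod3$ in $(Y/2m,Y/m]$ lies in $I_L$. There are $\gg Y/(m\LL)$ such primes. Summing over $m$ gives $|\cY|\gg100^{-L}Y/\LL\gg Y\LL^{-O(1)}$.

Next, \eqref{eq:scales} gives $p_1\cdots p_{j-1}\ge(A_j/A_1)^{18/5}$ whenever $p_i\in I_i$ for all $i<j$. Therefore
\[
|I_j|\le A_j^{11/10}\le A_1^{11/10}(p_1\cdots p_{j-1})^{11/36},
\]
and \eqref{eq:branching} follows.
\end{proof}

Let $\cQ$ be the set of integers $q>1$ that divide $y^2$ for some $y\in\cY$. Each $q\in\cQ$ is inert, and has the form $\prod_{j\le L}p_j^{e_j}$ with $p_j\in I_j$. We call $(e_1,\dots,e_L)\in\{0,1,2\}^L$ the \emph{type} of $q$. Note that $\tau(q)\le3^L\ll\LL^{O(1)}$.

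Write each cube-free integer $m\ge1$ as $u(m)v(m)^2$, with $u(m)v(m)$ square-free. Given a type, and $U,V\in\{1,2,4,\dots\}$, consider the $q\in\cQ$ of that type for which
\[
U\le u(q)<2U,\qquad V\le v(q)<2V.
\]
If this set is nonempty, we call it a \emph{class} with parameters $U,V$. The classes partition $\cQ$, and there are $\ll3^L\LL^2\ll\LL^{O(1)}$ of them. Since $u(q)v(q)>1$ divides an element of $\cY$, the parameters of every class satisfy
\begin{equation}\label{eq:UV}
H^{9/10}\ll UV\le Y.
\end{equation}

\section{New bounds on Farey clusters}\label{sec:clusters}

Fix a class $\cC$, with type $(e_1,\dots,e_L)$ and parameters $U,V$. For $\alpha\in\TT$, let
\[
S(\alpha):=\{q\in\cC:\ \|\alpha-a/q\|\le1/N\text{ for some }a\text{ with }\gcd(a,q)=1\},
\]
and let $w(\alpha)=w_{\cC}(\alpha):=|S(\alpha)|$. For $q\in S(\alpha)$, the residue $a\bmod q$ is unique, since $q\le Y^2<N/2$. Let
\[
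\mu:=U^2V^3/N.
\]
Then $\mu\le1$ by \eqref{eq:UV}, and $\int w\ll\mu$.

\begin{proposition}\label{prop:cluster}
We have
\[
\int|f|^2w^2\ll\LL^{O(1)}\bigl(X\mu H^3(Y/V)^{1/3}+UVX^2/N\bigr).
\]
\end{proposition}

The only spacing information that we use is the following count of pairs.

\begin{lemma}\label{lem:pairs}
Let $\delta>0$. For $r\ge1$, let $E_r\subseteq\TT$ be the set of points within $\delta$ of a reduced fraction with denominator $r$. If $r\ne r'$, then $E_r\cap E_{r'}$ has measure at most $8\delta^2rr'$.
\end{lemma}

\begin{proof}
Let $\ell=\operatorname{lcm}(r,r')$. The map $(a,a')\mapsto a/r-a'/r'$ is a homomorphism from $\ZZ/r\ZZ\times\ZZ/r'\ZZ$ onto $\ell^{-1}\ZZ/\ZZ$, so its fibres have size $rr'/\ell$. If both fractions are reduced, their difference is nonzero in $\TT$, because $r\ne r'$. At most $4\delta\ell$ nonzero elements of $\ell^{-1}\ZZ/\ZZ$ lie within $2\delta$ of $0$. So at most $4\delta rr'$ pairs of reduced fractions lie within $2\delta$ of each other. Each pair contributes measure at most $2\delta$.
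\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
\emph{Step 1: Decomposing a cluster.}
For $q=\prod_ip_i^{e_i}\in\cC$ and $1\le j\le L+1$, let $q_{<j}:=\prod_{i<j}p_i^{e_i}$. Let $n_j(\alpha)$ be the number of distinct values of $q_{<j}$ for $q\in S(\alpha)$. Thus $n_1=\one_{w\ge1}$ and $n_{L+1}=w$.

If $e_j=0$, then $n_{j+1}=n_j$. If $e_j\ge1$, let
\[
c_{j,k}(\alpha):=\#\{p\in I_j:\ p\mid q\text{ for some }q\in S(\alpha)\text{ with }q_{<j}=k\}.
\]
Then $n_{j+1}=\sum_kc_{j,k}$, while $n_j$ is the number of $k$ with $c_{j,k}\ge1$. Telescoping gives
\begin{equation}\label{eq:tree}
w=\one_{w\ge1}+\sum_{j:\ e_j\ge1}\ \sum_k(c_{j,k}-1)_+.
\end{equation}

For each such $j$, split the possible $k$ into the sets
\[
\cK=\cK(j,U',V'):=\{q_{<j}:\ q\in\cC,\ U'\le u(q_{<j})<2U',\ V'\le v(q_{<j})<2V'\},
\]
where $U',V'\in\{1,2,4,\dots\}$. In total, $\ll\LL^3$ of these sets are nonempty. So by \eqref{eq:tree} and Cauchy--Schwarz, it suffices to prove that
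\begin{equation}\label{eq:goal-1}
\int|f|^2\one_{w\ge1}\ll X\mu+UVX^2/N,
\end{equation}
and that for every nonempty $\cK=\cK(j,U',V')$ with $e_j\ge1$,
\begin{equation}\label{eq:goal-2}
\int|f|^2\biggl(\sum_{k\in\cK}(c_{j,k}-1)_+\biggr)^2\ll\LL^{O(1)}X\mu H^3(Y/V)^{1/3}.
\end{equation}

\emph{Step 2: Single fractions.}
For $q\in\cC$ and $\theta\in\RR$, orthogonality and \eqref{eq:injective} give
\[
\sum_{a\bmod q}|f(a/q+\theta)|^2\le q\cdot\#\{(x,x')\in\cX^2:\ x\equiv x'\bmod q\}\le qX+X^2.
\]
Integrate over $|\theta|\le1/N$ and sum over $q\in\cC$. Since $|\cC|\le UV$ and $q\le8UV^2$, we obtain \eqref{eq:goal-1}.

\emph{Step 3: A periodic majorant for branchings.}
Fix $\cK$ as in \eqref{eq:goal-2}. Then
\begin{equation}\label{eq:nodes}
|\cK|\le U'V',\qquad U'V'^2\le k\le8U'V'^2\quad(k\in\cK).
\end{equation}
Let $\delta:=8U'V'^2/N$, and let
\[
\cR:=\{q/q_{<j}:\ q\in\cC,\ q_{<j}\in\cK\}.
\]
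Each $r\in\cR$ has exactly one prime factor in $I_j$, and satisfies $u(r)\le2U/U'$ and $v(r)\le2V/V'$. Hence
\begin{equation}\label{eq:tails}
\delta\sum_{r\in\cR}r\ll\frac{U'V'^2}{N}\Bigl(\frac U{U'}\Bigr)^2\Bigl(\frac V{V'}\Bigr)^3=\frac\mu{U'V'}.
\end{equation}
With $E_r$ as in Lemma~\ref{lem:pairs}, define
\[
t(\beta):=\#\{p\in I_j:\ p\mid r\text{ for some }r\in\cR\text{ with }\beta\in E_r\},\qquad g:=t(t-1).
\]
The function $g$ is nonnegative, and it does not depend on an individual $k\in\cK$.

Suppose $q\in S(\alpha)$ and $q_{<j}=k\in\cK$, and write $q=kr$. Choose $a$ coprime to $q$ with $\|\alpha-a/q\|\le1/N$. Then $\|k\alpha-a/r\|\le k/N\le\delta$, so $k\alpha\in E_r$. It follows that $c_{j,k}(\alpha)\le t(k\alpha)$, whence
\begin{equation}\label{eq:majorant}
(c_{j,k}(\alpha)-1)_+^2\le g(k\alpha).
\end{equation}

Distinct primes counted by $t(\beta)$ come from distinct $r\in\cR$. So $g\le\sum_{r\ne r'}\one_{E_r\cap E_{r'}}$, where $r,r'$ run over $\cR$. Also $g\le|I_j|^2$. By Lemma~\ref{lem:pairs} and \eqref{eq:tails}, we get
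\begin{equation}\label{eq:g-norms}
\int g\ll\Bigl(\frac\mu{U'V'}\Bigr)^2,\qquad\|g\|_2\le|I_j|\Bigl(\int g\Bigr)^{1/2}\ll\frac{|I_j|\,\mu}{U'V'}.
\end{equation}

\emph{Step 4: Averaging over fibres.}
By \eqref{eq:nodes} and the bound $\tau(k)\le3^L$, we have $\sum_{k\in\cK}\tau(k)^7/k\ll\LL^{O(1)}/V'$. Apply Cauchy--Schwarz over $k$, followed by \eqref{eq:majorant}, Lemma~\ref{lem:fibre} and \eqref{eq:g-norms}. This shows that the left-hand side of \eqref{eq:goal-2} is at most
\begin{equation}\label{eq:block}
U'V'\sum_{k\in\cK}\int|f(\alpha)|^2g(k\alpha)\,d\alpha\ll X\mu^2+\LL^{O(1)}X\mu\,\frac{|I_j|}{V'^{1/2}}.
\end{equation}

It remains to bound $|I_j|$. Choose $q\in\cC$ with $q_{<j}\in\cK$, and choose $y=p_1\cdots p_L\in\cY$ with $q\mid y^2$. The integer $p_1\cdots p_{j-1}/v(q_{<j})$ is the product of those $p_i$ with $i<j$ and $e_i\ne2$, so it divides $y/v(q)$. Therefore $p_1\cdots p_{j-1}\le2V'Y/V$. By \eqref{eq:branching},
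\[
\frac{|I_j|}{V'^{1/2}}\ll\frac{H^3(V'Y/V)^{1/3}}{V'^{1/2}}\le H^3(Y/V)^{1/3}.
\]
Since $\mu\le1\le Y/V$, the bound \eqref{eq:block} now implies \eqref{eq:goal-2}.
\end{proof}

\section{Endgame}\label{sec:endgame}

\subsection{The variance}\label{subsec:variance}

Let $W(t):=\bigl(\frac{\sin(\pi t/4)}{\pi t/4}\bigr)^2$. Then $W\ge0$ on $\RR$ and $W\ge4/\pi^2$ on $[0,2]$. The Fourier transform of $W$ is $4(1-4|\xi|)_+$. So Poisson summation gives
\begin{equation}\label{eq:poisson}
\biggl|\sum_{m\in\ZZ}W(m/N)e(\theta m)\biggr|\le4N\cdot\one_{\|\theta\|\le1/N}.
\end{equation}
For $q\ge1$, let $\lambda_q:=\sum_{y\in\cY:\ q\mid y^2}y^{-2}$. For $n\in\ZZ$, let
\[
D(n):=\sum_{x\in\cX}\sum_{y\in\cY}W\Bigl(\frac{n-x^3}N\Bigr)\one_{y^2\mid n-x^3},\qquad
M(n):=\lambda_1\sum_{x\in\cX}W\Bigl(\frac{n-x^3}N\Bigr).
\]

\begin{theorem}\label{thm:variance}
We have
\[
\sum_{n\in\ZZ}|D(n)-M(n)|^2\ll\LL^{O(1)}H^{-9/10}N(X/Y)^2.
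\]
Moreover, $M(n)\gg\LL^{-O(1)}X/Y$ for all $n\in(N,2N]$.
\end{theorem}

\begin{proof}
If $n\in(N,2N]$ and $x\in\cX$, then $0<n-x^3\le2N$. Since $\lambda_1\ge|\cY|/Y^2$, the lower bound for $M(n)$ follows from Lemma~\ref{lem:moduli}.

Detecting divisibility by additive characters, and reducing fractions to lowest terms, we have
\[
\sum_{y\in\cY}\one_{y^2\mid m}-\lambda_1=\sum_{q\in\cQ}\lambda_q\sum_{a\in(\ZZ/q\ZZ)^\times}e(-am/q)\qquad(m\in\ZZ).
\]
Therefore $\sum_n(D(n)-M(n))e(\alpha n)=f(\alpha)\Omega(\alpha)$, where
\[
\Omega(\alpha):=\sum_{q\in\cQ}\lambda_q\sum_{a\in(\ZZ/q\ZZ)^\times}\sum_{m\in\ZZ}W(m/N)e((\alpha-a/q)m).
\]
If $q\mid y^2$, then $u(q)v(q)\mid y$. So $\lambda_q\le4/(YUV)$ when $q$ lies in a class with parameters $U,V$. By \eqref{eq:poisson}, it follows that
\[
|\Omega(\alpha)|\ll\sum_{\cC}\frac N{YUV}\,w_{\cC}(\alpha),
\]
where the sum runs over the $\ll\LL^{O(1)}$ classes. By Parseval, Cauchy--Schwarz and Proposition~\ref{prop:cluster},
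\begin{align*}
\sum_n|D(n)-M(n)|^2
&\ll\LL^{O(1)}\max_{\cC}\frac{N^2}{(YUV)^2}\biggl(\frac{XU^2V^3}NH^3\Bigl(\frac YV\Bigr)^{1/3}+\frac{UVX^2}N\biggr)\\
&=\LL^{O(1)}N\Bigl(\frac XY\Bigr)^2\max_{\cC}\biggl(\frac{H^3V^{2/3}Y^{1/3}}X+\frac1{UV}\biggr).
\end{align*}
By \eqref{eq:UV} and $Y=X/H^4$, the last maximum is $\ll H^{-1}+H^{-9/10}$.
\end{proof}

\subsection{Proofs of the main results}

From now on, $N$ denotes the parameter in the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H:=(T/8)^{1/8}$. We may assume $H\ge H_0$, since otherwise the result is trivial. Let $i\ge1$ be an integer with $2^i\le T$, and let $X:=(N/2^i)^{1/3}$. Then $X\ge N^{1/4}\ge T\ge H^8$, so Theorem~\ref{thm:variance} applies to $X$ and $H$. It shows that $D(n)>0$ for all but $O(X^3(\log N)^{O(1)}H^{-9/10})$ integers $n\in(X^3,2X^3]$.

If $D(n)>0$, then $n=x^3+y^2z$ for some $x\in\cX$, $y\in\cY$ and $z\in\ZZ$. Here $x,y\le X\le n^{1/3}$, and
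\[
0<z\le2X^3/(Y/2)^2=8H^8X\le Tn^{1/3}.
\]
Now sum over $i$, noting that $H^{-9/10}\ll T^{-9/80}\le T^{-1/9}$. The integers in $[1,N]$ not covered by any $i$ are at most $2N/T$, so they can be included in the exceptional set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost-all}]
Let $B=9(C_0+A)$, and assume $N$ is large in terms of $A$. Apply Theorem~\ref{thm:main} with $T=(\frac12\log N)^B$, and discard the integers $n\le N^{1/2}$. Taking $A=2$ gives the statement about primes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
The cusp is the only singular point of the curve $F=0$, so both it and its tangent line are defined over $\QQ$. In suitable rational coordinates, then, $F=cy^2z+G(x,y)$, where $c\ne0$ and $G$ is a binary cubic form. The coefficient of $x^3$ in $G$ is nonzero, since $F$ is irreducible. Complete the cube to remove the term $x^2y$, absorb the terms $xy^2$ and $y^3$ into $y^2z$, and rescale $z$. After clearing denominators, we obtain a nonsingular integer matrix $\Gamma$ and an integer $a\ne0$ with $F\circ\Gamma=aP$.

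Choose $\kappa=\kappa(F)\in(0,1)$ so that $|a|\kappa^3\le1$ and $\Gamma$ maps $[-\kappa,\kappa]^3$ into $[-1,1]^3$. Let $B$ be as in Corollary~\ref{cor:almost-all} for $A=1$, and let $N':=\kappa^3N/(\log N)^{3B}$. For large $N$, at least $N'/2$ integers $n\in[1,N']$ are values of $P$ on $\ZZ^3\cap[1,\kappa N^{1/3}]^3$. The corresponding integers $an$ are distinct, lie in $[-N,N]$, and are values of $F$ on $\ZZ^3\cap[-N^{1/3},N^{1/3}]^3$. So we may take $C_1=3B$. For bounded $N$, the value $F(0,0,0)$ suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:necessary}]
Choose a square-free integer $Q$, composed of primes $p\equiv1\bmod3$, such that $8T^3\prod_{p\mid Q}(1-1/p)\le1/2$. Choose $a$ that is a cubic nonresidue modulo each $p\mid Q$. The congruence $P\equiv a\bmod p$ has no solutions with $p\mid y$, and hence has exactly $p(p-1)$ solutions. So as $N\to\infty$, the number of integer points in $[-TN^{1/3},TN^{1/3}]^3$ with $P\equiv a\bmod Q$ is at most $(\frac12+o(1))N/Q$. At least $(\frac12-o(1))N/Q$ integers $n\equiv a\bmod Q$ in $[1,N]$ are therefore missed.
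\end{proof}

\begin{remark}\label{rmk:limits}
Step~4 of \S\ref{sec:clusters} needs each prime factor of $y$ to be bounded by a power of the product of the smaller ones, up to a power of $H$. A typical integer does not have this property, and $\cY$ is sparse as a result. So sharper divisor estimates alone would not remove the logarithms from Corollary~\ref{cor:values}.

For $x^3+y^3+z^3$, an analogue of Lemma~\ref{lem:fibre} is available with cube moduli. What is missing is the first bound in \eqref{eq:g-norms}. Because $z$ occurs linearly in $P$, the generating function attached to a node is supported on a small set. A cubic Weyl sum has no such property.
\end{remark}

\begin{thebibliography}{BCLZ26}

\bibitem[BCLZ26]{BCLZ26} S. Baier, C. C. Corrigan, S. B. Lynch, and L. Zhao, \emph{Lower and upper bounds for the large sieve with polynomial moduli}, preprint (2026), arXiv:2611.38704.

\bibitem[BGW24]{BGW24} T. Browning, J. Glas, and V. Y. Wang, \emph{Optimal sums of three cubes in $\mathbb{F}_q[t]$}, arXiv:2408.03668.

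\bibitem[BMW26]{BMW26} T. Browning, R. Munshi, and V. Y. Wang, \emph{Beyond the square-root barrier: cubic forms of Perazzo type}, preprint (2026), arXiv:2604.19045.

\bibitem[BZ08]{BZ08} S. Baier and L. Zhao, \emph{An improvement for the large sieve for square moduli}, J. Number Theory \textbf{128} (2008), 154--174.

\bibitem[CD26]{CD26} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, preprint (2026), arXiv:2611.29821.

\bibitem[Dav26]{Dav26} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, preprint (2026), arXiv:2611.38306.

\bibitem[GS22]{GS22} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022), 689--749.

\bibitem[HB98]{HB98} D. R. Heath-Brown, \emph{The circle method and diagonal cubic forms}, Philos. Trans. R. Soc. Lond. Ser. A \textbf{356} (1998), 673--699.

\bibitem[Hoo86]{Hoo86} C. Hooley, \emph{On Waring's problem}, Acta Math. \textbf{157} (1986), 49--97.

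\bibitem[Hoo97]{Hoo97} C. Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, Sieve methods, exponential sums, and their applications in number theory, London Math. Soc. Lecture Note Ser. \textbf{237} (1997), 175--185.

\bibitem[Lan89]{Lan89} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

\bibitem[Vau86]{Vau86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

\bibitem[Vau89]{Vau89} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem[Wan21]{Wan21} V. Y. Wang, \emph{Sums of cubes and the Ratios Conjectures}, arXiv:2108.03398.

\bibitem[Wan25]{Wan25} V. Y. Wang, \emph{Multiplicative structure in additive problems}, lecture slides, Universal Statistics in Number Theory, Simons Foundation, September 2025.

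\bibitem[Woo15]{Woo15} T. D. Wooley, \emph{Sums of three cubes, II}, Acta Arith. \textbf{170} (2015), 73--100.

\bibitem[Zha04]{Zha04} L. Zhao, \emph{Large sieve inequality with characters to square moduli}, Acta Arith. \textbf{112} (2004), 297--308.

\end{thebibliography}

\end{document}
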